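\documentclass{amsart}
\usepackage{amssymb,amsmath,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ev}{\operatorname{ev}}
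\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\mathrm{N}}

\title[Darmon periods and Deligne's conjecture]{Archimedean Darmon periods and Deligne's conjecture over arbitrary number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the automorphic periods of the base change of a non-CM weight two newform $f$ to an arbitrary number field $F$ with the periods of the abelian variety $A_f$. This yields the archimedean uniformization conjecture of Guitart--Masdeu--Molina for $\GL_2/F$, and Deligne's conjecture at the central point, for all but finitely many $p$-ordinary $f$ of level $Np^\infty$, and for every $f$ with one non-vanishing Dirichlet twist over an auxiliary field. We also prove that $L(E/K,1)$ is a rational multiple of the Birch--Swinnerton-Dyer period for every non-CM elliptic curve $E/\Q$ and every Galois number field $K$ containing a non-real root of unity.
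\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a number field with a real place $v$, and let $\Pi$ be a weight $2$ cuspidal representation of $\GL_2(\A_F)$. To each choice $\lambda$ of signs at the other real places, Guitart, Masdeu and Molina \cite{GMM} attach a complex torus $T_{\Pi,v}^\lambda$, built from the periods of $\Pi$. Archimedean Darmon points are constructed on this torus. In order to ask whether they are algebraic one first needs the uniformization conjecture \cite[Conjecture 3.8]{GMM}, which predicts a Hecke-equivariant isogeny
\begin{equation}\label{eq:oda}
T_{\Pi,v}^\lambda\longrightarrow (A_\Pi\times_{F,v}\C)(\C),
\end{equation}
where $A_\Pi/F$ is the abelian variety expected to correspond to $\Pi$.

For totally real $F$ this prediction goes back to Oda \cite{Oda}, who proved it for certain base changes to real quadratic fields, and to Yoshida \cite{Yos}; it underlies the construction of Darmon--Logan \cite{DL}. It was extended to fields of mixed signature, and tested numerically, in \cite{GMS}. When $F$ has a complex place the relevant locally symmetric spaces are not algebraic varieties, and no geometric link between the two sides of \eqref{eq:oda} is available, even if $\Pi$ comes from $\Q$.

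The same difficulty appears in the study of $L$-values. Let $f$ be a weight $2$ newform over $\Q$ with periods $\Omega_\pm$, and let $\sigma$ be an Artin representation of $\Gal(\Qb/\Q)$ on which complex conjugation has eigenspaces of dimensions $d^\pm$. Deligne's conjecture \cite{De79} asserts that
\begin{equation}\label{eq:deligne}
\frac{L(f,\sigma,1)}{\Omega_+^{d^+}\,\Omega_-^{d^-}\,g(\det\sigma)}
\end{equation}
is algebraic and $\Aut(\C)$-equivariant, where $g$ denotes the Gauss sum. Shimura's work \cite{Shi} covers Dirichlet characters and representations attached to weight one forms, Bouganis--Dokchitser \cite{BD} treated false Tate curve towers, and Kufner \cite{Kuf} proved Deligne's conjecture for Hecke characters, which is the relevant case when $f$ has complex multiplication. For general $\sigma$ it is usually taken as a hypothesis, as in \cite{DEW}.

In this note we prove both conjectures for a large class of forms coming from $\Q$, with no condition on the signature, the class number or the Galois group of the fields involved. \emph{Throughout, $f$ is a weight $2$ newform without complex multiplication, of any level and nebentypus}, and $\pi_F$ is its base change to $F$. The torus $T_{\Pi,v}^\lambda$ is the one attached to the group $\GL_2/F$. Fix an odd prime $p$, an isomorphism $\C\simeq\Qb_p$ and an integer $N$ prime to $p$. Let $\cH(N,p)$ be the set of those $f$ which are ordinary at $p$ and have level dividing $Np^m$ for some $m$. By Hida theory, this set is infinite as soon as it is non-empty.

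\begin{theorem}\label{thm:A}
\begin{enumerate}
\item Let $F$ be any number field. For all but finitely many $f\in\cH(N,p)$, the isogeny \eqref{eq:oda} exists for $\Pi=\pi_F$, every real place $v$ and every $\lambda$, and Deligne's conjecture holds for $\sigma=\Ind_F^\Q\chi$ for every finite order Hecke character $\chi$ of $F$.
\item Let $\sigma$ be any Artin representation. For all but finitely many $f\in\cH(N,p)$, the function $L(f,\sigma,s)$ is holomorphic and non-zero at $s=1$, and Deligne's conjecture holds for $\sigma$.
\end{enumerate}
\end{theorem}

For an individual $f$, ordinary or not, one non-zero $L$-value suffices.

\begin{theorem}\label{thm:B}
For every number field $F$ there is a number field $K_F$, independent of $f$, with the following property. If $L(f/K_F,\theta,1)\neq0$ for some Dirichlet character $\theta$, then the conclusions of Theorem \ref{thm:A}(1) hold for $f$.
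\end{theorem}

In the next statement no non-vanishing is assumed. It applies to every Galois extension of $\Q$ containing a non-real root of unity, for instance to the division fields $\Q(E[n])$ with $n\geq3$.

\begin{theorem}\label{thm:C}
Let $E/\Q$ be an elliptic curve without complex multiplication. Let $K$ be a Galois extension of an abelian number field $K_0$, unramified at the infinite places of $K_0$, with signature $(r_1,r_2)$ and discriminant $d_K$. Then, as the Birch--Swinnerton-Dyer conjecture predicts,
\[
\frac{\sqrt{|d_K|}\;L(E/K,1)}{\Omega_+^{r_1+r_2}\,|\Omega_-|^{r_2}}\in\Q .
\]
\end{theorem}

We should be clear about what remains open. The finite exceptional sets in Theorem \ref{thm:A} are not effective, so for a given elliptic curve \eqref{eq:oda} still depends on the hypothesis of Theorem \ref{thm:B}. We do not treat forms which are not base changes, nor division quaternion algebras, and we prove nothing about the algebraicity of the Darmon points themselves.

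In Section \ref{sec:artin} we replace the missing geometry by Artin formalism. The use of Brauer induction follows Deligne \cite{De73}; the additional point is a description of all relations generated by characters with the same signs, which lets us isolate a single real place. Section \ref{sec:hida} supplies non-zero central values by $p$-adic deformation to non-central ones. This idea is used by Januszewski \cite{Jan}, and the interpolating function is an analogue of the improved $p$-adic $L$-function of Greenberg--Stevens \cite{GS}. The three theorems are deduced in Section \ref{sec:tori}. All of this requires $\pi_F$ to exist, which is known by Langlands \cite{Lan} for towers of cyclic extensions and by Dieulefait \cite{Die} for totally real fields. In the Appendix we derive the general case from Dieulefait's theorem.

\section{Automorphic periods and Artin formalism}\label{sec:artin}

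In this section we recall the periods of $\pi_F$ and show that they are monomials in $\Omega_\pm$, provided that a suitable central value is non-zero.

\subsection{Set up}
For a finite order character $\chi$ of a number field $F$ we put $L(f/F,\chi,s)=L(f,\Ind_F^\Q\chi,s)$. The Euler factors of $L(f,\sigma,s)$ at $s=1$ are finite, non-zero, algebraic and $\Aut(\C)$-equivariant, so finitely many of them can be ignored. By Theorem \ref{thm:BC}, the function $L(f/F,\chi,s)$ is then the $L$-function of the cuspidal representation $\pi_F\otimes\chi$, and it is holomorphic at $s=1$. By Brauer's theorem every $L(f,\sigma,s)$ is meromorphic.

To keep track of equivariance we work with complex functions of $\iota\in\Aut(\C)$, and regard $c\in\Qb$ as the function $\iota\mapsto\iota(c)$. We write $x\sim y$ if $x\in\Qb^\times y$. Let $L_f$ be the Hecke field of $f$ and let $\gamma^\pm$ be $L_f$-bases of $H_1(A_f(\C),\Q)^\pm$. Put
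\[
\Omega_\pm(\iota)=\int_{\gamma^\pm}2\pi i f^\iota(z)\,dz,\qquad
\bg(\sigma)(\iota)=g(\det\sigma^\iota),\qquad
\bc(\sigma)=\Omega_+^{d^+}\Omega_-^{d^-}\bg(\sigma),
\]
and $\bL(\sigma)(\iota)=L(f^\iota,\sigma^\iota,1)$. Then $\bc(\sigma\oplus\sigma')\sim\bc(\sigma)\bc(\sigma')$, and Deligne's conjecture for \eqref{eq:deligne} reads
\[
\bL(\sigma)\in\Qb\,\bc(\sigma).
\]
It holds for Dirichlet characters by \cite{Shi}.

Let $F$ have signature $(r_1,r_2)$. The \emph{sign} of a character of $F$ is the collection $\varepsilon\in\{\pm1\}^{r_1}$ of its values at the complex conjugations; the character is \emph{even} if they are all $1$. Let $\omega_\iota$ be the harmonic form of degree $r_1+r_2$, holomorphic at each real place, attached to the Whittaker-normalized new vector of $\pi_F^\iota$. Let $\omega_\iota^\varepsilon$ be its projection to the $\varepsilon$-eigenspace of $\pi_0(\GL_2(F_\infty))$. We use the following theorem of Harder and Hida (\cite{Hi94a}; see also \cite{BSW}).

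\begin{theorem}\label{thm:hida}
There are nowhere vanishing functions $p_F^\varepsilon$ such that the classes $\omega_\iota^\varepsilon/p_F^\varepsilon(\iota)$ are the conjugates of one cohomology class with algebraic coefficients. After rescaling the forms $\omega_\iota$ by a constant depending only on $F$, one has
\[
\bL(\Ind_F^\Q\chi)\in\Qb\;\bg(\Ind_F^\Q\chi)\,p_F^\varepsilon
\]
for every finite order character $\chi$ of sign $\varepsilon$.
\end{theorem}

The usual statement involves the Gauss sum of $\chi$. It transforms under $\Aut(\C)$ like that of $\chi|_{\A_\Q^\times}=\det\Ind\chi\cdot\det\Ind1$, and we have absorbed the constant $\bg(\Ind 1)$ in the normalization. Note that $\bL(\Ind\chi)$ vanishes either everywhere or nowhere.

\subsection{Characters with the same sign}
For a finite Galois extension $K/M$ let $R(K/M)$ be the ring of virtual characters of $\Gal(K/M)$. Let $J(K/M)$ be the span of the elements $\Ind_{M'}^M(\chi-\chi')$, where $M\subseteq M'\subseteq K$ and $\chi,\chi'$ are one-dimensional characters of $\Gal(K/M')$ with the same sign. Write $R(M)$ and $J(M)$ for the unions over $K$. These subgroups are stable under induction, and they are ideals by the theorems of Mackey and Brauer.

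By \cite[Proposition 1.5]{De73}, a virtual character of dimension $0$ is an integral combination of elements $\Ind(\chi-1)$. Hence
\begin{equation}\label{eq:dim0}
x-x(1)\in J(K/M)\quad\text{for all $x\in R(K/M)$, if $K/M$ is unramified at infinity.}
\end{equation}

\begin{lemma}\label{lem:J}
An element $x\in R(M)$ lies in $J(M)$ if and only if it vanishes at $1$ and at every complex conjugation in $\Gal(\Qb/M)$.
\end{lemma}
\begin{proof}
The condition is clearly necessary. For each real place $v$ of $M$ choose a quadratic character $\chi_v$ which is odd exactly at $v$, and let $R'(M)$ be the span of $J(M)$, $1$ and the $\chi_v$. The condition is sufficient for $x\in R'(M)$, as one sees by evaluating $a+\sum a_v(\chi_v-1)$.

First, $R'(M)$ contains every one-dimensional character. Indeed, let $\chi,\chi'$ be quadratic characters which are odd on disjoint non-empty sets of places, and let $M'$ be the field cut out by $\chi\chi'$. Then
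\[
(1-\chi)(1-\chi')=(1+\chi\chi')(1-\chi)=\Ind_{M'}^M(1-\chi)\in J(M),
\]
since $\chi$ is even on $M'$. By induction the products of distinct $\chi_v$ lie in $R'(M)$, and they realize all signs.

Second, $\Ind_{M'}^MR'(M')\subseteq R'(M)$ when $M'=M(\sqrt d)$ is quadratic. As $\Ind1$ is a sum of characters, we need only treat $\Ind\chi_{v'}$. Let $\chi_{v'}$ cut out $M'(\sqrt\alpha)$, and let $v$ be the place below $v'$. The norm $m$ of $\alpha$ is negative exactly at $v$, and $d$ is positive at $v$. Thus neither $m$ nor $dm$ is a square, and $\Ind\chi_{v'}$ has dihedral image of order $8$. The cyclic subgroup of order $4$ fixes $M''=M(\sqrt{dm})$, so $\Ind\chi_{v'}=\Ind_{M''}^M\chi''$ for a character $\chi''$. A real place of $M$ which splits in $M''$ is different from $v$ and splits in $M'$, so it splits completely in $M'(\sqrt\alpha)$. Therefore $\chi''$ is even, and $\Ind\chi''\equiv\Ind_{M''}^M1$ modulo $J(M)$.

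Now let $x\in R(K/M)$ satisfy the condition. Brauer's theorem gives $1=\sum\Ind y_i$, with $y_i$ a virtual character of a nilpotent subgroup, and $x=\sum\Ind(y_ix)$. So we may assume that $\Gal(K/M)$ is nilpotent. An irreducible character is then a product $\sigma_2\sigma'$ of characters of a $2$-group and of a group of odd order. By \eqref{eq:dim0} it is congruent to $\sigma'(1)\sigma_2$. Finally $\sigma_2$ is induced from a one-dimensional character through a tower of quadratic extensions, and so it lies in $R'(M)$.
\end{proof}

\subsection{Period relations}

\begin{proposition}\label{prop:R}
Let $K/M$ be Galois and let $\theta$ be an even Dirichlet character with $L(f/K,\theta,1)\neq0$. Then $\bL(\theta\Ind_M^\Q x)$ is finite and nowhere zero for every $x\in R(K/M)$. The map
\[
\rho\colon x\longmapsto \bL(\theta\Ind_M^\Q x)/\bc(\theta\Ind_M^\Q x)\pmod{\Qb^\times}
\]
is a homomorphism which is trivial on $J(K/M)$.
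\end{proposition}
\begin{proof}
Let $\chi$ be a one-dimensional character of $H=\Gal(K/M')$. By the Aramata--Brauer theorem \cite[Chapter 2]{MM}, the character $|H|(\mathrm{reg}_H-1)$ is a sum of monomial characters. Multiplying by $\chi$, the same holds for $|H|(\mathrm{reg}_H-\chi)$. Hence $L(f/K,\theta,s)/L(f/M',\chi\theta,s)$ is holomorphic at $s=1$, and $L(f/M',\chi\theta,1)\neq0$. By Theorem \ref{thm:hida} the conjugate values are non-zero too, and the first assertion follows from Brauer's theorem. The same theorem shows that $\rho(\Ind_{M'}^M\chi)$ depends only on $M'$ and on the sign of $\chi$.
\end{proof}

\begin{proposition}\label{prop:periods}
For every Artin representation $\sigma$ there is a Galois number field $K_\sigma\ni i$, independent of $f$, such that $\bL(\theta\sigma)\sim\bc(\theta\sigma)$ whenever $\theta$ is even and $L(f/K,\theta,1)\neq0$ for some Galois number field $K\supseteq K_\sigma$.
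\end{proposition}
\begin{proof}
Let $\eta$ be the quadratic character of $\Q(i)$. By Lemma \ref{lem:J} we have $\sigma-d^+-d^-\eta\in J(K_\sigma/\Q)$ for $K_\sigma$ large enough. Proposition \ref{prop:R}, with $M=\Q$, gives $\rho(\sigma)=\rho(1)^{d^+}\rho(\eta)^{d^-}$. This is trivial by Shimura's theorem.
\end{proof}

\section{Central values in ordinary families}\label{sec:hida}

The goal of this section is the following non-vanishing statement.

\begin{proposition}\label{prop:nonzero}
For every number field $K$ one has $L(f/K,1)\neq0$ for all but finitely many $f\in\cH(N,p)$.
\end{proposition}

By Proposition \ref{prop:R} we are free to replace $K$ by a larger Galois number field. We take $K$ totally imaginary, of degree $2r$. There are only finitely many inertial types of conductor dividing $N$, so we can also assume that $K$ contains a totally real field over which all of them become unipotent. Ordinary forms are not supercuspidal at $p$. Hence, by Theorem \ref{thm:BC}, $\pi_K$ is the local base change of $f$ at every place, for all $f\in\cH(N,p)$. In particular there is one neat level $U^p$ away from $p$, of type $\Gamma_1(\mathfrak n)$, at which all these $\pi_K$ have fixed vectors.

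\subsection{Ordinary cohomology}
The forms in $\cH(N,p)$ belong to finitely many Hida families \cite{Hi86}. Fix one of them. Its coefficient ring $\II$ is a domain, finite over $\Z_p[[T]]$, so a non-zero element of $\II$ vanishes at only finitely many points $x\colon\II\to\Qb_p$. There is a character $\kappa\colon\Z_p^\times\to\II^\times$ which specializes to $t^{k-2}\epsilon_x(t)$, with $\epsilon_x$ of finite order, at an arithmetic point $x$ of weight $k$. The restriction to $\Gal(\Qb/K)$ of the Galois pseudo-character of the family defines an $\II$-valued system $\Lambda$ of unramified Hecke eigenvalues for $\GL_2/K$.

Let $Y$ be the locally symmetric space of $\GL_2/K$ of level $U^p$, with Iwahori level at $p$. Put $\cO_p=\cO_K\otimes\Z_p$, and let $\cD$ be the continuous dual of the module of continuous functions $\cO_p\times\cO_p^\times\to\II$ which are homogeneous of degree $\kappa\circ\Nm$. We use the control theorem, valid over any number field (\cite{Hi94b}, \cite[\S6]{KT}; see \cite{BSW} for the language of distributions): the ordinary part of $H_c^*(Y,\cD)$ is computed by a perfect complex $C$ of $\II$-modules, and at an arithmetic point $x$ the cohomology of $C\otimes_x\Qb_p$ is, Hecke-equivariantly, the classical ordinary compactly supported cohomology of parallel weight $k$ and character $\epsilon_x\circ\Nm$.

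Let $M\subseteq H^r(C)$ be the $\Lambda$-eigenspace, and let $M_x\subseteq H^r(C\otimes_x\Qb_p)$ be the $\Lambda_x$-eigenspace.

\begin{lemma}\label{lem:control}
For all but finitely many arithmetic points $x$, one has $M\otimes_x\Qb_p=M_x$ and $M_x$ consists of cuspidal classes.
\end{lemma}
\begin{proof}
The module $M$ is the kernel of a map $H^r(C)\to H^r(C)^m$. After inverting one non-zero element of $\II$, all the $H^i(C)$ and the cokernel of this map become free. This gives the first assertion. By \cite{Har}, the eigensystems of non-cuspidal classes come from sums of two algebraic Hecke characters. But absolute irreducibility of the pseudo-character on $\Gal(\Qb/K)$ is an open condition on $x$, and it holds at the non-CM points by \cite{Rib}.
\end{proof}

\subsection{The evaluation morphism}
The function $(a,b)\mapsto\kappa(\Nm b)$ on $\cO_p\times\cO_p^\times$ is invariant under the matrices $\left(\begin{smallmatrix}\cO_p^\times&\cO_p\\0&1\end{smallmatrix}\right)$. We restrict a class to the closed $r$-dimensional cycle given by the torus $\mathrm{diag}(t,1)$, pair it with this function, and integrate. This defines an $\II$-linear map
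\[
\ev\colon H^r(C)\longrightarrow\II,
\]
compatible with specialization. At an arithmetic point of weight $k$ it is the classical modular symbol attached to an extreme weight vector. On the class of a finite vector $\varphi=\otimes\varphi_u$ in a cuspidal representation $\Pi$, normalized to be unitary, it is therefore a non-zero constant times
\begin{equation}\label{eq:zeta}
L(\Pi,s_k)\prod_{u\nmid\infty}\frac{Z(\varphi_u,s)}{L(\Pi_u,s)}\Big|_{s=s_k},
\qquad |s_k-\tfrac12|=\tfrac{k-2}2;
\end{equation}
see \cite{Hi94a} or \cite{BSW}. Here $s_k$ is an extreme critical point, $Z$ is the local Hecke integral, and each quotient is entire.

\begin{proof}[Proof of Proposition \ref{prop:nonzero}]
If the statement fails, there is a family with infinitely many weight $2$ points $x$ such that $L(f_x/K,1)=0$. At each of them the base change of $f_x$ contributes to $M_x$, so $M$ has positive rank by Lemma \ref{lem:control}. By that lemma, strong multiplicity one and \eqref{eq:zeta}, $\ev(M)$ vanishes at infinitely many points. Thus $\ev(M)=0$.

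Now take an arithmetic point $y$ of weight $k\geq6$ as in Lemma \ref{lem:control}. Then $M_y\neq0$ is the ordinary part of the contribution of a cuspidal representation $\Pi$, and $\ev$ vanishes on it. Since $s_k$ is critical and $|s_k-\frac12|\geq2$, the Euler product and the functional equation give $L(\Pi,s_k)\neq0$. For $u\nmid p$ take $\varphi_u$ new, so that the quotient in \eqref{eq:zeta} is non-zero. For $u\mid p$ the Kirillov function of the ordinary vector is a geometric progression. The quotient therefore divides $L(\Pi_u,s)^{-1}$, up to a monomial, and the zeros of the latter satisfy $|\mathrm{Re}(s)|\leq\frac12$. So \eqref{eq:zeta} is non-zero, which is a contradiction.
\end{proof}

\section{Period tori and abelian varieties}\label{sec:tori}

In this section we prove the theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:B}]
For each sign $\varepsilon$ choose a character $\chi_\varepsilon$ of $F$ of that sign, and let $K_F$ be the compositum of the fields $K_\sigma$ of Proposition \ref{prop:periods} for $\sigma=\Ind_F^\Q\chi_\varepsilon$. Since $i\in K_F$, we may assume that $\theta$ is even. Comparing Proposition \ref{prop:periods} with Theorem \ref{thm:hida} for the character $\chi_\varepsilon\theta$, we obtain
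\begin{equation}\label{eq:factor}
p_F^\varepsilon\sim(\Omega_+\Omega_-)^{r_2}\prod_{v\text{ real}}\Omega_{\varepsilon_v}.
\end{equation}
A second application of Theorem \ref{thm:hida} gives Deligne's conjecture for every $\Ind_F^\Q\chi$, whether or not its $L$-value vanishes.

Let $\Pi=\pi_F$, let $L_\Pi\subseteq L_f$ be its field of definition, and let $R_\Pi\subseteq R_f$ be the rings of integers. We recall the description of the torus from the proof of \cite[Proposition 3.5]{GMM}. One starts with the form of sign $\lambda$ which is holomorphic at $v$. The connection morphisms $\delta_v^\pm$ send it to its two eigencomponents $\omega^{(\lambda,\pm)}$, up to a common factor. It is rescaled so that the first one is a rational class; the second is then $\tau$ times a rational class, with $\tau\in L_\Pi\otimes\C$. Up to isogeny,
\[
T_{\Pi,v}^\lambda=(L_\Pi\otimes\C)/(R_\Pi+\tau R_\Pi).
\]
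By \eqref{eq:factor} we have
\[
\tau\sim p_F^{(\lambda,-)}/p_F^{(\lambda,+)}\sim\Omega_-/\Omega_+ .
\]
Both $\tau$ and $\Omega_-/\Omega_+$ depend only on $\iota|_{L_f}$, so their ratio lies in $L_f^\times$. Hence $T_{\Pi,v}^\lambda\otimes_{R_\Pi}R_f$ is $R_f$-equivariantly isogenous to $(L_f\otimes\C)/(R_f\Omega_++R_f\Omega_-)$, and so to $A_f(\C)$.

Put $m=[L_f:L_\Pi]$. By Faltings's theorem and \cite{Rib}, $\mathrm{End}_F(A_f)\otimes\Q$ is a central simple algebra of degree $m$ over $L_\Pi$. Since $v$ is real, it acts on $H_1(A_f(\C),\Q)^+$, which has dimension $m$ over $L_\Pi$, so it is a matrix algebra. Thus $A_\Pi$ exists and $A_f$ is isogenous over $F$ to $A_\Pi^m$. We have shown that the $m$-th powers of the two sides of \eqref{eq:oda} are $R_\Pi$-equivariantly isogenous, and Poincar\'e reducibility concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (1) follows from Proposition \ref{prop:nonzero} for $K_F$ and Theorem \ref{thm:B} with $\theta=1$. Part (2) follows from Proposition \ref{prop:nonzero} for $K_\sigma$ and Propositions \ref{prop:R} and \ref{prop:periods}.
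\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
If $L(E/K,1)=0$ there is nothing to prove. Otherwise Proposition \ref{prop:R} applies to $K/K_0$ with $\theta=1$, and \eqref{eq:dim0} gives $\rho(\mathrm{reg})=\rho(1)^{[K:K_0]}$. This is trivial because $\Ind_{K_0}^\Q1$ is a sum of Dirichlet characters. Therefore
\[
L(E/K,1)\sim\Omega_+^{r_1+r_2}\Omega_-^{r_2}\sqrt{d_K}.
\]
Both sides are constant functions of $\iota$, so their ratio is rational. Finally $\Omega_-\in i\R$, and $d_K$ has sign $(-1)^{r_2}$.
\end{proof}

\section{Appendix: Base change to arbitrary number fields}

We now establish the automorphy used above. If $k$ is totally real, the cuspidal base change $\pi_k$ exists by \cite[Theorem 1.2]{Die}. By local-global compatibility it is the local base change of $f$ at every place.

\begin{theorem}\label{thm:BC}
Let $k$ be totally real and let $F/k$ be any finite extension. There is a cuspidal representation $\pi_F$ of $\GL_2(\A_F)$ which is the local base change of $\pi_k$ at every place, except perhaps above those where $\pi_k$ is supercuspidal.
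\end{theorem}

We sum the Whittaker series of all \'etale algebras of a given degree, and show that the total is invariant under a Fourier transform which mixes the signatures. The orbital integrals are those of Jacquet--Rallis \cite{JR}. The induction by partial Fourier transforms is modelled on the local arguments of Zhang \cite{Zha} and Beuzart-Plessis \cite{BP}.

\subsection{Set up}
Until \S\ref{ss:descent} we assume that $\pi_k$ has no supercuspidal component. Fix a non-trivial character $\psi$ of $\A_k/k$. For an \'etale $k$-algebra $F$, let $\pi_F$ be the restricted product of the local base changes, in its Kirillov model for $\psi\circ\mathrm{Tr}$. At infinity we use smooth vectors. Let $w$ be the Weyl element, and put
\[
D_F(y)=\sum_{\xi\in F^\times}y(\xi),\qquad \delta_F(y)=D_F(wy)-D_F(y).
\]
The functional $D_F$ is invariant under the upper triangular matrices of $\GL_2(F)$, and $\delta_F$ under the diagonal ones. If the theorem holds for each factor of $F$, then $\delta_F=0$.

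Each $\pi_{k,v}$ is the generic constituent of the representation induced from a pair $(\nu_1|\cdot|^{-1/2},\nu_2|\cdot|^{-1/2})$. Either both inducing characters are unitary, or $\nu_1$ is unitary and $\nu_2=\nu_1|\cdot|$. In the second case we call $v$ \emph{special}. The real places are special, with $\nu_1=1$. For an \'etale $k_v$-algebra $A$ and a Schwartz function $\Psi\in\cS(A^2)$, put
\[
K_\Psi(\eta)=\int_{A^\times}\Psi(t,\eta/t)\,\nu_1(\Nm t)\,\nu_2(\Nm(\eta/t))\,d^\times t .
\]
By \cite[\S\S1, 3, 5, 6]{JL} these are the Kirillov functions of the full induced representation of $\GL_2(A)$, and $w$ acts through the Fourier transform of $\Psi$. If $v$ is not special, they make up $\pi_A$. If $v$ is special, $|K_\Psi(\eta)|$ has a limit when one field component of $\eta$ tends to $0$, and $\pi_A$ is the subspace where these limits vanish. In both cases \emph{$\pi_A$ consists of the $K_\Psi$ which lie in $L^2(A^\times,d^\times\eta)$}, and $w$ is an isometry of it.

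\subsection{Orbital integrals}
Let $V=k_v^n$ and $W_n=M_n(k_v)\times V\times V^*$, with the natural action of $G=\GL_n(k_v)$. For $x=(X,u,u^*)$ write
\[
P(t)=\det(t-X),\qquad u^*(t-X)^{-1}u=\xi(t)/P(t).
\]
Let $\Delta_+(x)$ and $\Delta_-(x)$ be the determinants of the matrices with columns $X^iu$ and with rows $u^*X^i$, for $0\leq i<n$. Then $\Delta=\Delta_+\Delta_-$ is, up to sign, the resultant of $P$ and $\xi$. On the \emph{regular} locus $\Delta\neq0$ the action is free, and the orbits correspond to the coprime pairs $(P,\xi)$ with $P$ monic of degree $n$ and $\deg\xi<n$. For $\Phi\in\cS(W_n)$ and regular $x$ define
\[
O(\Phi)(P,\xi)=\int_G\Phi(gx)\,\nu_1(\Delta_+(gx))\,\nu_2(\Delta_-(gx))\,dg .
\]
Choose $x$ in its orbit so that the $X^iu$ form the standard basis. Then the entries of $g$ and of $\Delta g^{-1}$ are polynomials in $gx$. It follows that, for some $a$ and every $b$,
\begin{equation}\label{eq:bound}
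|O(\Phi)(P,\xi)|\ll\max(1,|\Delta|^{-1})^a\,(1+\|(P,\xi)\|)^{-b},
\end{equation}
and that $O(\Phi)$ has bounded support if $v$ is finite. If $v$ is unramified and $\Phi$ is the characteristic function of $W_n(\cO_v)$, then $O(\Phi)$ is supported on integral pairs, and counting lattices gives $|O(\Phi)|\leq|\Delta|^{-2n}$.

Let $\cF_X$ and $\cF_V$ be the Fourier transforms in $X$ and in $(u,u^*)$. They commute with each other and with $G$.

\begin{lemma}\label{lem:descent}
\begin{enumerate}
\item Let $\alpha$ generate an \'etale algebra $A$ of degree $n$, with characteristic polynomial $P$. The function $\Phi|\alpha\colon\eta\mapsto O(\Phi)(P,\xi)$, where $\xi(\alpha)=P'(\alpha)\eta$, is of the form $K_\Psi$, and $(\cF_V\Phi)|\alpha=w(\Phi|\alpha)$. It is continuous in $(\Phi,\alpha)$, and locally constant in $\alpha$ if $v$ is finite.
\item For $b\in k_v^\times$ there is $\Phi_b\in\cS(M_n(k_v))$, continuous in $(\Phi,b)$, such that $(\cF_X\Phi)_b$ is the Fourier transform of $\Phi_b$ and the following holds. Write $M_n(k_v)=W_{n-1}\times k_v$ in block form, and put $\Phi_{a,b}=\Phi_b(\cdot,a)$. Then
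\[
O(\Phi)\big((t-a)Q-\zeta,\;bQ\big)=O(\Phi_{a,b})(Q,\zeta).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), identify $V$ with $A$, identify $V^*$ with $A$ by the trace, and take $X=\alpha$ and $H=A^\times$. Then $\Delta_+$ and $\Delta_-$ are constant multiples of $\Nm u$ and $\Nm u^*$, and $\eta=uu^*$. In (2), take $(u,u^*)=(e_n,be_n^*)$ and $H=\GL_{n-1}(k_v)$. Then $\Delta_\pm$ are constant multiples of their analogues on $W_{n-1}$. In both cases the required function of the remaining variables is a constant times
\[
\int_{G/H}\Phi(gx)\,(\nu_1/\nu_2)(\det g)\,dg .
\]
Here $G/H$ is the closed orbit of $\alpha$, respectively of $(e_n,be_n^*)$, and $g$ runs over representatives with $g^{\pm1}$ polynomially bounded on that orbit. The integral converges in the Schwartz space, and it commutes with the Fourier transform in the remaining variables.
\end{proof}

For a global $\alpha$ or $b$, these constructions preserve the standard characteristic functions at almost all places. Iterating (2) gives coordinates $(a_i,b_i)_{1\leq i\leq n}$ on a Zariski open set $\cU_n\simeq(k_v\times k_v^\times)^n$ of regular pairs. The measure $dP\,d\xi/|\Delta|$ equals $\prod da_i\,d^\times b_i$, and on the fibre above a separable $P$ it is a multiple of $d^\times\eta$. We use it to define $\|O(\Phi)\|\in[0,\infty]$, the $L^2$-norm.

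Put $\cS^0=\cS(W_n)$ if $v$ is not special. If $v$ is special, let $\cS^0$ be the closure in $\cS(W_n)$ of the functions with $\|O(\Phi)\|<\infty$.

\begin{lemma}\label{lem:L2}
The operators $\cF_X$ and $\cF_V$ preserve $\|O(\Phi)\|$, and hence $\cS^0$. If $\Phi\in\cS^0$, then $\Phi|\alpha\in\pi_A$ for all $\alpha$, and $\Phi_{a,b}\in\cS^0$ for all $a,b$.
\end{lemma}
\begin{proof}
For $\cF_V$ this follows fibre by fibre from Lemma \ref{lem:descent}(1). For $\cF_X$ we use induction and Lemma \ref{lem:descent}(2), since the Fourier transform on $M_n=W_{n-1}\times k_v$ is the product of $\cF_X$, $\cF_V$ and the transform in $a$. If $\|O(\Phi)\|<\infty$, the last assertions hold for almost all parameters by Fubini's theorem. They then hold in general by continuity.
\end{proof}

In particular, $O(\cF_X\Phi)$ and $O(\cF_V\Phi)$ depend only on $O(\Phi)$.

Let $v$ be finite. We say that $\Phi$ has \emph{type $0$} if $O(\Phi)\in C_c^\infty(\cU_n)$. For $1\leq j<n$, we say that $\Phi$ has \emph{type $j$} if, for each $\Phi'\in\cS(W_j)$ obtained by fixing $(a_i,b_i)_{i>j}$, the function $O(\cF_X\Phi')$ is supported above a compact set of separable polynomials.

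\begin{lemma}\label{lem:dense}
For each $j$, the square-integrable orbital integrals of functions of type $j$ are dense in $L^2$.
\end{lemma}
\begin{proof}
Every element of $C_c^\infty(\cU_n)$ is an orbital integral, which settles $j=0$. The map $(g,X,b)\mapsto g(X,e_n,be_n^*)$ is a submersion onto $\{u^*u\neq0\}$. So, by induction, the product of an orbital integral on $W_j$ with a $C_c^\infty$ function of $(a_i,b_i)_{i>j}$ is an orbital integral on $W_n$. Apply this to $O(\cF_X^{-1}\Phi'')$, with $\Phi''$ of type $0$, and use Lemma \ref{lem:L2}.
\end{proof}

\subsection{A summation formula}
Let $\Phi=\otimes\Phi_v$ be an adelic Schwartz function with all $\Phi_v\in\cS^0$. Put
\[
D_n(\Phi)=\sum_{(P,\xi)}\prod_vO(\Phi_v)(P,\xi),
\]
where $(P,\xi)$ runs over the regular pairs defined over $k$. The pairs which contribute lie in a lattice, and the height of $\Delta$ is polynomial in their size. So the sum converges absolutely by \eqref{eq:bound}. A separable $P$ contributes $D_F(\Phi|\alpha)$, where $F=k[\alpha]=k[t]/P$.

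\begin{proposition}\label{prop:poisson}
Assume Theorem \ref{thm:BC} for the extensions of $k$ of degree less than $n$. Suppose that for each $0\leq j<n$ some $\Phi_v$ has type $j$. Then $D_n(\cF_X\Phi)=D_n(\Phi)$.
\end{proposition}
\begin{proof}
We use induction, the case $n=0$ being trivial. At the place of type $0$, we can multiply $\Phi_v$ by a function of $u^*u$ vanishing near $0$ without changing $O(\Phi_v)$. This operation commutes with $\cF_X$. So only pairs with $\deg\xi=n-1$ contribute to either side, and
\[
D_n(\Phi)=\sum_{b\in k^\times}\sum_{a\in k}D_{n-1}(\Phi_{a,b}),
\]
with a similar formula for $\cF_X\Phi$. The function $\Phi_{a,b}$ inherits the types $j<n-1$, and we claim that
\[
D_{n-1}(\Phi_{a,b})=D_{n-1}(\cF_X\Phi_{a,b})=D_{n-1}(\cF_V\cF_X\Phi_{a,b}).
\]
The first equality is the induction hypothesis. For the second, $\cF_V$ commutes with multiplication by functions of $P$, so the place of type $n-1$ ensures that only separable polynomials contribute to either side. For each of them we use $\delta_F=0$, together with Lemmas \ref{lem:descent}(1) and \ref{lem:L2}. Poisson summation in $a$ now replaces $\Phi_b$ by its full Fourier transform, which is $(\cF_X\Phi)_b$.
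\end{proof}

\subsection{The archimedean places}
Let $v$ be real. The Fourier transform in $u^*$ identifies $\Phi$ with a function $\tilde\Phi(X,z)$, where $z\in V^2$. It turns the action of $G$ twisted by $(\nu_1/\nu_2)\circ\det=|\det|^{-1}$ into the untwisted action $(gXg^{-1},gz)$. Let $\Xi$ be the open set of $(X,z)$ such that $X$ has distinct real eigenvalues and the two components of $z$ generate $V$ over $\R[X]$. We call $\Phi$ \emph{real} if $\tilde\Phi\in C_c^\infty(\Xi)$.

Let $A=\prod A_j$, with each $A_j$ equal to $\R$ or $\C$. The Jacquet integral $\mathcal J(h)(\eta)=|\Nm\eta|\,\hat h(\eta)$ is a continuous equivariant surjection $C^\infty(\PP^1(A))\to\pi_A$. Suppose that $\tilde\Psi\in\cS(A^2)$ vanishes wherever some component $z_j\in A_j^2$ is zero. A change of variables gives
\begin{equation}\label{eq:jacquet}
K_\Psi=\mathcal J(h),\qquad h(z)=\int_{A^\times}\tilde\Psi(tz)\,d^\times t .
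\end{equation}
In particular, real functions lie in $\cS^0$.

\begin{lemma}\label{lem:arch}
Let $A$ have degree $n$. Let $\cV\subseteq\pi_A$ be a closed subspace, stable under the torus $A^\times$, which contains $(\cF_X\Phi)|\alpha$ for every real $\Phi$ and every generator $\alpha$ of $A$. Then $\cV\supseteq\mathcal J(C_c^\infty(A^\times))$.
\end{lemma}
\begin{proof}
\textit{Reduction to one factor.} Let $M=\prod\GL_\R(A_j)\subseteq G$, with Lie algebra $\fm$. Choose $Y\in A$ whose components generate the $A_j$, and $H\in A$ with distinct real components. For large $R$, the element $\alpha_R=RH+Y$ generates $A$. If $\Phi$ is real, so is $\Phi^R=\psi(-R\tr HX)\Phi$. Up to a scalar, $(\cF_X\Phi^R)|\alpha_R=K_\Psi$ with
\[
\tilde\Psi(z)=R^{\dim G/M}\int_{G/A^\times}(\cF_X\tilde\Phi)(g\alpha_Rg^{-1}-RH,\,gz)\,dg .
\]
Fix a small $\epsilon>0$. By rapid decay, the region $\|g\alpha_Rg^{-1}-RH\|>\epsilon R$ contributes $o(1)$ in $\cS(V^2)$. On its complement, the inverse function theorem at $H$ lets us write $g=\exp(Z/R)m$ with $Z\in\fm^\perp$ and $m\in M$. The first argument then has norm comparable to $\|Z\|+\|mYm^{-1}\|$, uniformly in $R$, and it tends to $[Z,H]+mYm^{-1}$. By dominated convergence, $\tilde\Psi$ tends in $\cS(V^2)$ to a non-zero constant times
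\[
\int_{M/A^\times}\int_{\fm^\perp}(\cF_X\tilde\Phi)(mYm^{-1}+U,\,mz)\,dU\,dm .
\]
The inner integral is the Fourier transform on $\fm$ of the restriction of $\tilde\Phi$ to $\fm\times V^2$. This restriction can be any product of real functions for the blocks, provided that their spectra are disjoint. We arrange this by translating each block by a scalar, which only multiplies the limit by a constant. Thus $\cV$ contains the tensor products of the vectors obtained for the $A_j$, and we may assume that $A$ is a field. For $A=\R$, formula \eqref{eq:jacquet} yields every $h$.

\textit{The case $A=\C$.} Identify $V^2$ with $M_2(\R)$, and take $\tilde\Phi(X,z)=\beta(z)\phi(z^{-1}Xz)$. Here $\beta\in C_c^\infty(G)$ has integral $1$, and $\phi$ is a test function on the matrices with distinct real eigenvalues. By \eqref{eq:jacquet}, $(\cF_X\Phi)|i$ is a non-zero multiple of $\mathcal J(h_\phi)$, where $h_\phi(z)=\hat\phi(z^{-1}iz)$. Write $z=(1,\zeta)$. The map $\zeta\mapsto z^{-1}iz$ identifies $\C\smallsetminus\R$ with the hyperboloid $x_0^2-x_1^2-x_2^2=1$ of matrices of trace $0$ and determinant $1$. In suitable coordinates it is
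\[
(x_0,x_1,x_2)=\frac{(|\zeta|^2+1,\;2\,\mathrm{Re}\,\zeta,\;|\zeta|^2-1)}{2\,\mathrm{Im}\,\zeta}.
\]

Let $\mu$ be a distribution on $\PP^1(\C)$ which kills all the functions $h_\phi(\zeta)$ and $h_\phi(i\zeta)$. By the Hahn--Banach theorem, it suffices to show that $\mu$ is supported on $\{0,\infty\}$. On the two sheets $x_0=\pm e$, where $e=(1+x_1^2+x_2^2)^{1/2}$, it defines tempered distributions $\mu_\pm(x_1,x_2)$. Let $\hat\mu(y_0,y_1,y_2)$ be the Fourier transform of the resulting distribution on the hyperboloid. It is smooth in $y_0$, with values in distributions, and by hypothesis it vanishes for $y_0^2<y_1^2+y_2^2$. So the restrictions of $\hat\mu$ and $\partial\hat\mu/\partial y_0$ to $y_0=0$ are supported at the origin. This says that $\mu_++\mu_-$ and $e(\mu_+-\mu_-)$ are polynomials.

Since $dx_1dx_2=|x_0|(\mathrm{Im}\,\zeta)^{-2}d\zeta$, we find that $\mu=\mathrm{sgn}(\mathrm{Im}\,\zeta)\,Q_1\,d\zeta$ off the real axis, with $Q_1$ a rational function of $\zeta$ and $\bar\zeta$. In the same way $\mu=\mathrm{sgn}(\mathrm{Re}\,\zeta)\,Q_2\,d\zeta$ off the imaginary axis. The first quadrant gives $Q_1=Q_2$ and the second gives $Q_1=-Q_2$. Hence both vanish.
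\end{proof}

\subsection{Proof of the theorem without supercuspidal places}
We use induction on $n=[F:k]$. Choose a set $S$ of $2n$ finite places of $k$ which are not special. At $n$ of them we choose $\Phi_v$ of types $0,\dots,n-1$. At the other $n$ we ask that $\cF_V\Phi_v$ have these types. By Lemmas \ref{lem:L2} and \ref{lem:dense}, this can be done so that $y_v=(\cF_X\Phi_v)|\alpha_v$ is non-zero for some generator $\alpha_v$ of $F\otimes_kk_v$. Put $y_S=\otimes_{v\in S}y_v$. Take $\Phi_v$ real at infinity, and arbitrary in $\cS^0$ at the remaining places. Then
\[
D_n(\cF_X\Phi)=D_n(\Phi)=D_n(\cF_V\Phi)=D_n(\cF_V\cF_X\Phi).
\]
The outer equalities are Proposition \ref{prop:poisson}. The middle one is Dieulefait's theorem, because only totally real algebras contribute.

Let $\alpha$ be a generator of $F$ close to $\alpha_v$ for all $v\in S$. At one finite place outside $S$, we multiply $\cF_X\Phi_v$ by characteristic functions of shrinking neighbourhoods of the minimal polynomial of $\alpha$. Dominated convergence gives
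\[
\delta_F\big((\cF_X\Phi)|\alpha\big)=0 .
\]
Let $\pi'$ be the component of $\pi_F$ at the finite places outside $S$. Every pure tensor in $\pi'$ occurs in this identity, as one sees by taking $\cF_X\Phi_v$ supported near $X=\alpha$ at finitely many places. Let $\cV$ be the space of $y\in\pi_{F,\infty}$ with $\delta_F(y\otimes y_S\otimes\pi')=0$. It is closed. It is stable under the elements of $F^\times$ close to $1$ at $S$, and so under $F_\infty^\times$. By weak approximation and continuity, it contains $(\cF_X\Phi_\infty)|\alpha$ for every generator $\alpha$ of $F_\infty$. Lemma \ref{lem:arch} now gives $\cV\supseteq\mathcal J(C_c^\infty(F_\infty^\times))$.

It remains to produce an automorphic form. The treatment of $S$ is that of the converse theorem with restricted ramification \cite{CPS}. Let $U_S$ be a principal congruence subgroup above $S$ which fixes $y_S$, and let $\Gamma$ be the group of elements of $\GL_2(F)$ which lie in $U_S$. Let $I=C^\infty(\PP^1(F_\infty))\otimes\pi'$. For $h\in I$ put
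\[
\ell(h)=D_F(\mathcal Jh\otimes y_S),\qquad \ell'(h)=D_F\big(w(\mathcal Jh\otimes y_S)\big).
\]
Then $\ell$ is invariant under the upper triangular elements of $\Gamma$, which fix $\infty$, and $\ell'$ under the lower triangular ones, which fix $0$. For $x\in\PP^1(F)$, let $B_x\subset\PP^1(F_\infty)$ be the open set of points which differ from $x$ at every infinite place. We have shown that $\ell=\ell'$ on functions supported in $B_0\cap B_\infty$.

Write $\gamma\in\Gamma$ as $\gamma^+\gamma^-$, with $\gamma^+\in\Gamma$ upper triangular and $\gamma^-\in\Gamma$ lower triangular. For $h$ supported in $B_\infty\cap B_{\gamma^{-1}\infty}\cap B_0$ we have
\[
\ell(\gamma h)=\ell(\gamma^-h)=\ell'(\gamma^-h)=\ell'(h)=\ell(h).
\]
Applying this to $\gamma t^{-1}$ and $th$, with $t\in\Gamma$ a translation, replaces $B_0$ by $B_{t^{-1}0}$. These sets cover $\PP^1(F_\infty)$, so $\ell\circ\gamma=\ell$ on $B_\infty\cap B_{\gamma^{-1}\infty}$. The restrictions of the $\ell\circ\gamma$ to the sets $B_{\gamma^{-1}\infty}$ therefore glue to a continuous $\Gamma$-invariant functional $\tilde\ell$ on $I$. It is non-zero, since on $B_\infty$ it is given by Fourier series whose coefficients do not all vanish.

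By weak approximation, $\GL_2(\A_F)=\GL_2(F)\,U_S\,\GL_2(\A_F^S)$. For $h$ finite under a maximal compact subgroup, the function $\gamma ug\mapsto\tilde\ell(gh)$ is then a well-defined automorphic form; its moderate growth follows from the continuity of $\tilde\ell$. Let $\Pi$ be an irreducible subquotient of the representation that these forms generate. It agrees with $\pi'$ at the finite places outside $S$, and $\Pi_\infty$ is a constituent of $C^\infty(\PP^1(F_\infty))$.

If $\Pi$ were not cuspidal, its Hecke eigenvalues would come from two Hecke characters, which would be algebraic in view of $\Pi_\infty$. The Galois representation of $f$ would then be reducible over $F$, contrary to \cite{Rib}. So $\Pi$ is cuspidal, hence generic, and $\Pi_\infty=\pi_{F,\infty}$. Repeating the argument with a set disjoint from $S$, and using strong multiplicity one, we get $\Pi\simeq\pi_F$. \qed

\subsection{Supercuspidal places}\label{ss:descent}
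Let $s(k)$ be the sum, over the supercuspidal places of $\pi_k$, of the orders of the projective images of the local parameters. These images are finite solvable groups. We argue by induction on $s(k)$, having settled the case $s(k)=0$.

Choose a supercuspidal place $v_0$, and a cyclic extension of $k_{v_0}$ of prime degree $l$ inside the field cut out by the projective parameter. By the Grunwald--Wang theorem there are totally real cyclic extensions $k_i/k$ of degree $l$ which have this completion at $v_0$ and are non-split at the other supercuspidal places. We may also prescribe their splitting at finitely many further places. Then $s(k_i)<s(k)$, so the theorem holds over $k_i$. Take $k_1,k_2,k_3$ such that $F'=Fk_1k_2k_3$ has degree $l^3$ over $F$. By \cite{Lan}, $\pi_{Fk_i}$ descends to a cuspidal representation $\Pi_i$ over $F$. Below, $\eta_i$ and $\eta_i'$ denote characters of $\Gal(Fk_i/F)$.

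The representations $\Pi_i$ and $\Pi_j$ have the same cuspidal base change to $Fk_ik_j$, so they differ by a twist $\eta_i\eta_j$. After twisting we may assume $\Pi_1=\Pi_2=\Pi$. Then
\[
\Pi_3\simeq\Pi\otimes\eta_1\eta_3\simeq\Pi\otimes\eta_2\eta_3' .
\]
Since $\pi_{F'}$ is cuspidal, $\Pi$ has no self-twist by a non-trivial character of $\Gal(F'/F)$, and so $\eta_1=1$. Thus $\Pi$ is a descent of $\pi_{Fk_3}$ for every choice of $k_3$. Any place of $k$ which is not supercuspidal splits in some $k_3$, so $\Pi$ has the required components above it. This proves Theorem \ref{thm:BC}. \qed

\end{document}
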